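\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Om}{\Omega}
\newcommand{\pd}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Generic failure of the Dirichlet problem for minimal graphs and the special Lagrangian equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $n\ge3$ and codimension $m\ge2$, we show that the minimal surface system has no solution for an open and dense set of continuous boundary data. This includes the cases $n=3$ and $m=2$, which the 1977 theorem of Lawson--Osserman does not reach. For the special Lagrangian equation with any subcritical phase, we show that an open and dense set of data produces a solution which is not locally $C^{1,1}$. Thus, on a uniformly convex domain, each problem is classically solvable either for all continuous data or for a nowhere dense set of them.
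\end{abstract}

\section{Introduction}

\textbf{Interior estimates and continuous boundary data}

The gradient estimate of Bombieri--De Giorgi--Miranda \cite{BDM69}, combined with the work of Jenkins--Serrin \cite{JS68}, solves the minimal hypersurface equation on a smooth convex domain for every continuous boundary datum. The Hessian estimates of Warren--Yuan and Wang--Yuan \cite{WY09,WY14} do the same for the special Lagrangian equation when the phase is critical or supercritical. Both estimates have maximum principle proofs, due to Korevaar \cite{K87} and Shankar \cite{S24} respectively.

\medskip\noindent
\textbf{What is left in the other cases?}

The paper \cite{S24} is motivated by the question of how much of the hypersurface theory survives in higher codimension. For graphs of maps $\R^n\to\R^m$, the Dirichlet problem on a convex domain is always solvable when $n=2$ \cite{O86,LO77}. Lawson--Osserman \cite{LO77} proved that it has no solution on the ball if the datum is a large multiple of a homotopically nontrivial map $S^{n-1}\to S^{m-1}$ with $n>m$. Such maps exist only for $n\ge4$ and $m\ge3$. Ding--Jost--Xin \cite{DJX} gave codimension two examples on a class of mean convex domains. We know of no earlier example on the ball with $n=3$ or $m=2$. In the positive direction, solutions exist for data which are small in $C^2$ \cite{W04}, or suitably close to codimension one data \cite{DJX}.

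For subcritical phases, singular solutions of the special Lagrangian equation were built by Nadirashvili--Vl\u adu\c t \cite{NV10} and Wang--Yuan \cite{WY13}. Mooney--Savin \cite{MS24} found a Lipschitz solution whose gradient graph is not minimal. More recently, Bhattacharya--Orriols--Skorobogatova \cite{BOS} found a $C^{1,1}$ solution which is not $C^2$, and Fan--Li--Wang \cite{FLW} disproved the gradient estimate in terms of the oscillation. These constructions do not say whether the failure is exceptional or typical.

\medskip\noindent
\textbf{Main result of this paper}

We prove that it is typical. Outside the classical cases, the continuous data which admit a classical solution form a nowhere dense set. For the minimal surface system this happens whenever $n\ge3$ and $m\ge2$, and the remaining data we construct have no solution even in a very weak sense. For the special Lagrangian equation it happens at every subcritical phase. The bad data are dense in every H\"older norm below the scale invariant one.

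\medskip\noindent
\textbf{A topological approach}

Both proofs are pointwise. Explicit barriers locate the solution roughly, and a topological invariant shows that no regular solution can lie there. This makes the obstruction stable under uniform perturbations of the data.

For the special Lagrangian equation, the phase bounds the number of very negative eigenvalues of the Hessian. By Morse theory, certain homology groups of the sublevel sets then vanish. The maximum of two quadratic subsolutions forces one of these groups to be nonzero.

For the minimal surface system, the level sets of a steep solution stay near minimal submanifolds of $\Om$. Level sets of codimension one are kept apart by the maximum principle, but those of codimension two are not. We prescribe boundary values for which they must cross, and detect the crossing with the Brouwer degree.

\medskip\noindent
\textbf{New ideas to localize the obstruction}

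To get density, the obstruction has to be produced by a small change of an arbitrary datum. We place it in a thin cap at the boundary. For the minimal surface system we also lift it to the tip of a thin needle in the target. A logarithmic barrier shows that the solution clings to the needle, whatever the rest of the datum may be. The crossing comes from a complex harmonic polynomial with an isolated zero.

\smallskip
Several ingredients are borrowed. The maximum principle for minimal varieties is in the form used by White \cite{Wh10}. A singular function of Green type also appears, for a different purpose, in the cutoff of \cite{S24}. The Morse argument is modelled on Andreotti--Frankel \cite{AF59}. That maxima of partially convex functions cannot always be smoothed was observed in complex analysis by Diederich--Forn\ae ss \cite{DF85}. The crossing of level sets is related to the failure of the Rad\'o--Kneser--Choquet theorem in dimension three \cite{La96}.

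\section{Statement of results}

Throughout, $\Om\subset\R^n$ is a bounded domain with smooth boundary.

We begin with the minimal surface system for $f:\Om\to\R^m$,
\begin{equation}\label{mss}
\pd_i\big(\sqrt{\det g}\,g^{ij}\big)=0,\qquad
\pd_i\big(\sqrt{\det g}\,g^{ij}\pd_jf\big)=0,\qquad g=I+Df^TDf.
\end{equation}
By a \emph{solution with datum $\psi$} we mean a map $f\in C(\ov\Om;\R^m)$, equal to $\psi$ on $\pd\Om$, whose graph over $\Om$ is the support of a stationary $n$-varifold in $\Om\times\R^m$. This includes classical solutions and the locally Lipschitz weak solutions of \eqref{mss} considered in \cite{LO77}.

\begin{thm}[Minimal surface system]\label{thm:mss}
Let $n\ge3$ and $m\ge2$. There is an open set $\cU\subset C(\pd\Om;\R^m)$ such that:

(i) no $\psi\in\cU$ is the datum of a solution of \eqref{mss};

(ii) every smooth map $\pd\Om\to\R^m$ is the limit, in $C^\alpha$ for all $\alpha<1$, of a sequence of smooth maps in $\cU$.

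\noindent In particular, $\cU$ is dense.
\end{thm}

Next we consider the special Lagrangian equation \cite{HL82},
\begin{equation}\label{slag}
F(D^2u):=\sum_{i=1}^n\arctan\lambda_i(D^2u)=\Theta,\qquad |\Theta|<n\pi/2.
\end{equation}
If $\Om$ is uniformly convex, each $\psi\in C(\pd\Om)$ is the datum of a unique viscosity solution $u\in C(\ov\Om)$, by Harvey--Lawson \cite{HL09}. We call $u$ \emph{tame} in an open set $U$ if $u\in C^1(U)$ and
\[
\mathcal H^n\big(\{(x,Du(x)):x\in U,\ Du\text{ is not differentiable at }x\}\big)=0.
\]
Functions in $C^2$ or $C^{1,1}_{loc}$ are tame. So are those in $W^{2,p}_{loc}$ with $p>n$, since then $x\mapsto(x,Du)$ is differentiable almost everywhere and maps null sets to $\mathcal H^n$-null sets. A $C^1$ function whose gradient graph is a real analytic submanifold is also tame, because the tangent planes are vertical only on a proper analytic subset.

\begin{thm}[Subcritical phase]\label{thm:slag}
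Let $n\ge3$, $|\Theta|<(n-2)\pi/2$, and let $\Om$ be uniformly convex. There is an open set $\cU\subset C(\pd\Om)$ such that:

(i) for $\psi\in\cU$, the viscosity solution of \eqref{slag} is not tame in $\Om$;

(ii) every smooth function on $\pd\Om$ is the limit, in $C^{1,\alpha}$ for all $\alpha<1$, of a sequence of smooth functions in $\cU$ which is bounded in $C^2$.

\noindent In particular, $\cU$ is dense. Moreover, for a residual set of $\psi\in C(\pd\Om)$, the solution is not tame in $\Om\cap B$ for any ball $B$ centered on $\pd\Om$.
\end{thm}

Together with the classical existence theorems, these give a complete alternative.

\begin{thm}[Dichotomy]\label{thm:dich}
Let $n\ge2$ and let $\Om$ be uniformly convex. For \eqref{mss} or \eqref{slag}, let $\mathcal S$ be the set of continuous data which admit a solution in $C^2(\Om)\cap C(\ov\Om)$.

(i) For \eqref{mss}, $\mathcal S$ is the whole space if $n=2$ or $m=1$, and is nowhere dense otherwise.

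(ii) For \eqref{slag}, $\mathcal S$ is the whole space if $|\Theta|\ge(n-2)\pi/2$, and is nowhere dense otherwise.
\end{thm}

\begin{rem}
The density statements fail above the scale invariant norms, which are $C^{0,1}$ for \eqref{mss} and $C^{1,1}$ for \eqref{slag}. Indeed, the implicit function theorem gives classical solutions of \eqref{mss} for data small in $C^{1,\alpha}$, and of \eqref{slag} for data $C^{2,\alpha}$-close to a quadratic solution. Also, the singularities in Theorem \ref{thm:slag} must be allowed to approach the boundary. By Savin's theorem \cite{Sa07}, data uniformly close enough to a quadratic solution give a solution which is smooth on a prescribed compact subset.
\end{rem}

\begin{rem}
The singular solutions of \cite{NV10,WY13,BOS} are tame, and that of \cite{MS24} is not. So Theorem \ref{thm:slag} says that a generic solution is more singular than the examples with minimal gradient graphs. We do not prove that a generic solution fails to be $C^1$. In Theorem \ref{thm:mss}, we make no claim about nonstationary weak solutions, which satisfy only the second equation in \eqref{mss}.
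\end{rem}

\section{Preliminaries}

\textbf{1. Exposed points.} A point of $\pd\Om$ is \emph{exposed} if $\Om$ lies in a ball whose boundary passes through it. Every bounded domain has such a point, and all boundary points of a uniformly convex domain are exposed. After a rigid motion, we take this point to be the origin and write $x=(x',x_n)$. Then there is $c\in(0,1/4]$ such that
\begin{equation}\label{cap}
x_n\ge c|x|^2\ \text{ on }\ov\Om,\qquad \Om=\{x_n>h(x')\}\ \text{ near }0,\qquad cI\le D^2h\le c^{-1}I,
\end{equation}
with $h(0)=0$ and $Dh(0)=0$. For small $t$, the cap $\Om_t=\Om\cap\{x_n<t\}$ is convex and has diameter $O(\sqrt t)$.

\medskip\noindent
\textbf{2. Maximum principle for minimal graphs.} A $C^2$ function on an open subset of $\R^{n+m}$ is \emph{$n$-convex} if its Hessian has nonnegative trace on every $n$-plane. Equivalently, the sum of its $n$ smallest eigenvalues is nonnegative. Given a solution $f$ of \eqref{mss}, let $M$ and $\Gamma$ be its graphs over $\ov\Om$ and $\pd\Om$.

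\begin{lemma}[cf. \cite{Wh10}]\label{lem:mp}
Let $E\subset M$ be compact. Let $\Phi$ be continuous on $E$ and $n$-convex near each point of $E\setminus\Gamma$. Then $\max_E\Phi$ is attained on $\Gamma$ or on the relative boundary of $E$ in $M$.
\end{lemma}
\begin{proof}
After adding $\ep|Z|^2$, it suffices to exclude a local maximum at $Z_0\in M\setminus\Gamma$ when all the traces are positive. Subtracting $|Z-Z_0|^4$ makes the maximum strict. Choose a smooth nondecreasing $\chi\ge0$ which is positive at $\Phi(Z_0)$ and vanishes below a slightly smaller value. Near $Z_0$, the vector field $\chi(\Phi)D\Phi$ has compact support on $M$. Its divergence on a plane $P$ is $\chi'|\nabla_P\Phi|^2+\chi\operatorname{tr}_PD^2\Phi$, which is nonnegative, and positive near $Z_0$. This contradicts stationarity.
\end{proof}

\noindent
\textbf{3. Green function of a slit.} For $\zeta\in\C$, set
\begin{equation}\label{green}
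\mathcal G(\zeta)=\frac1\pi\int_{-3}^3\frac{\log|\zeta-t|}{\sqrt{9-t^2}}\,dt-\log\frac32
=\log\Big|\frac{\zeta+\sqrt{\zeta^2-9}}3\Big|.
\end{equation}
This is the Green function of $\C\setminus[-3,3]$ with pole at infinity. It is continuous, vanishes exactly on $[-3,3]$, and satisfies $0\le\mathcal G(\zeta)\le\log(1+|\zeta|)$.

\medskip\noindent
\textbf{4. Index bound for subcritical phases.} For $|\Theta|<(n-2)\pi/2$, put $q=\lfloor n/2-\Theta/\pi\rfloor$. Since $1<n/2-\Theta/\pi<n-1$,
\begin{equation}\label{q}
1\le q\le n-2,\qquad (n-2q-2)\frac\pi2<\Theta\le(n-2q)\frac\pi2,
\end{equation}
and $q\ge2$ if the last inequality is an equality. If a symmetric matrix $A$ has $q+1$ eigenvalues at most $-a$, then $F(A)\le(n-2q-2)\pi/2+(q+1)/a$. We can therefore fix $a=a(n,\Theta)>0$ such that
\begin{equation}\label{index}
F(A)=\Theta\quad\Longrightarrow\quad A+aI\text{ has at most $q$ nonpositive eigenvalues.}
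\end{equation}

\noindent
\textbf{5. Homology of sublevel sets.} We use integer coefficients.

\begin{lemma}\label{lem:morse}
Let $U=\Om_t$ be a small cap, and let $u\in C(\ov U)$ be a viscosity solution of \eqref{slag} with subcritical phase which is tame in $U$. Let $w=u+a|x|^2/2+\ell$, with $\ell$ affine. Then $H_q(\{w<\mu\}\cap U)=0$ for every $\mu\in\R$.
\end{lemma}
\begin{proof}
Let $S$ be a $q$-cycle in $\{w<\mu\}$, and choose $\delta>0$ with $w<\mu-4\delta$ on $S$. The function $b_0=-\log(x_n-h(x'))-\log(t-x_n)$ is positive and convex, and tends to infinity at $\pd U$. Put $w_1=w+\ep b_0-p\cdot x$. For small $\ep>0$ and $|p|$, we have $w_1\ge w-\delta$ on $U$ and $w_1<\mu-3\delta$ on $S$.

Consider the map $D(w+\ep b_0)$. It is a locally Lipschitz function of $(x,Du)$. By tameness, it sends the points where it is not differentiable to a null set. By Sard's lemma, the same is true of the points where it has a singular derivative. So we can choose $p$ such that, at every critical point of $w_1$, the gradient $Du$ is differentiable and $D^2w_1$ is nonsingular. At such a point $u$ has a second order Taylor expansion, so \eqref{slag} holds there. By \eqref{index}, the index of $D^2w_1$ is at most $q$.

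The critical points $x_i$ form a closed discrete subset of $U$. If $P_i$ is the Taylor polynomial of $w_1$ at $x_i$, then $w_1-P_i=o(|x-x_i|^2)$ and $Dw_1-DP_i=o(|x-x_i|)$. Using a cutoff, we may replace $w_1$ by $P_i$ in a small ball without creating critical points. We then smooth the result by a fine $C^1$ approximation elsewhere. This gives a proper Morse function $w_2$ with $|w_2-w_1|\le\delta$, all of whose indices are at most $q$.

Let $U'=\{w_2<\mu-2\delta\}$, so that $S\subset U'\subset\{w<\mu\}$. By Morse theory \cite{M63}, $H_{q+1}(U,U')=0$. Since $U$ is convex and $q\ge1$, also $H_q(U)=0$. Hence $H_q(U')=0$, and $S$ bounds in $\{w<\mu\}$.
\end{proof}

\noindent
\textbf{6. Regularized maximum.} Mollifying the maximum with an even kernel gives a smooth function $\mathfrak m$ on $\R^3$, with bounded first and second derivatives, such that $\max\le\mathfrak m\le\max+1$ and $\mathfrak m(t_1,t_2,t_3)=t_1$ whenever $t_1\ge\max(t_2,t_3)+2$.

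\section{Singularities for subcritical phases by two quadratic barriers}

\begin{prop}\label{prop:slag}
Let $|\Theta|<(n-2)\pi/2$, let $0\in\pd\Om$ be exposed, and let $\vp_0\in C^\infty(\pd\Om)$. For all small $\tau>0$ there is $\vp_\tau\in C^\infty(\pd\Om)$ with
\[
\|\vp_\tau-\vp_0\|_{C^0}\le C\tau,\qquad \|\vp_\tau\|_{C^2}\le C,
\]
where $C$ is independent of $\tau$, and with the following property. If $u\in C(\ov\Om)$ is a viscosity solution of \eqref{slag} and $|u-\vp_\tau|\le\tau$ on $\pd\Om$, then $u$ is not tame in $\Om_{2\tau}$.
\end{prop}

\begin{proof}
After subtracting an affine function, we may assume that $\vp_0$ and its tangential gradient vanish at $0$. By \eqref{cap}, $|\vp_0|\le C_0x_n$ on $\pd\Om$.

\medskip\noindent
\textbf{Step 1: two subsolutions.} Write $x=(\xi,z,x_n)$ with $\xi\in\R^{q+1}$ and $z\in\R^{n-q-2}$. Let
\[
Q^+=-|\xi|^2+\tfrac74\xi_1^2,\qquad Q^-=-|\xi|^2+\tfrac74\xi_2^2.
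\]
Each form has only $q$ negative eigenvalues, but their average has $q+1$:
\begin{equation}\label{avg}
-|\xi|^2\le\tfrac12(Q^++Q^-)\le-\tfrac18|\xi|^2.
\end{equation}
With $b=c/2$ and $\eta=b/(2n)$, define
\[
v^\pm=K\Big[7\tau-2x_n\pm(x_n-\tau)+\eta\,Q^\pm(\xi)+b\big(|z|^2+x_n^2\big)\Big].
\]
The Hessian of $v^\pm$ has the eigenvalues $-2K\eta$, $\frac32K\eta$ and $2Kb$, with multiplicities $q$, $1$ and $n-q-1$. Hence
\[
F(D^2v^\pm)=(n-2q)\frac\pi2+\frac1{2K}\Big[\frac{q-4/3}{\eta}-\frac{n-q-1}{b}\Big]+O(K^{-3}).
\]
The bracket is positive when $q\ge2$. By \eqref{q}, $F(D^2v^\pm)>\Theta$ for large $K$ in all cases. We fix such a $K$, independent of $\tau$, with
\begin{equation}\label{K}
K\ge\max(2,4C_0),\qquad K\eta c/8\ge a/c+6.
\end{equation}

\noindent
\textbf{Step 2: boundary data.} By \eqref{cap}, the quadratic terms in the bracket defining $v^\pm$ are at most $x_n/2$, and $\eta|\xi|^2\le x_n/12$. Using $|\vp_0|\le Kx_n/4$ and \eqref{avg}, we find on $\pd\Om$
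\begin{align}
v^\pm&\le K(6\tau-x_n/2)\le\vp_0-2\tau &&\text{if }x_n\ge28\tau,\label{far}\\
\max(v^+,v^-)&\ge2K\tau\ge\vp_0 &&\text{if }x_n\le2\tau.\label{near}
\end{align}
Set $\vp_\tau=\tau\,\mathfrak m(\vp_0/\tau,v^+/\tau,v^-/\tau)$. By \eqref{far}, $\vp_\tau=\vp_0$ for $x_n\ge28\tau$. On the rest of $\pd\Om$, the functions $\vp_0$ and $v^\pm$ are $O(\tau)$, their tangential gradients are $O(\sqrt\tau)$, and their second derivatives are bounded. This gives the stated bounds for $\vp_\tau$.

\medskip\noindent
\textbf{Step 3: a linked sphere.} Let $u$ be as in the statement. Then $|u-\max(\vp_0,v^+,v^-)|\le2\tau$ on $\pd\Om$. Since $v^\pm$ are smooth strict subsolutions, $u\ge v^\pm-2\tau$ in $\Om$. The function
\[
w=u+\frac a2|x|^2-K(7\tau-2x_n)
\]
therefore satisfies
\begin{equation}\label{axis}
w\ge K|x_n-\tau|-2\tau\ge-2\tau\qquad\text{on }\Om\cap\{\xi=0\}.
\end{equation}

Let $S$ be the set of boundary points near $0$ where $z=0$ and $v^+=v^-$. It is given by
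\[
h(\xi,0)+\tfrac78\eta(\xi_1^2-\xi_2^2)=\tau.
\]
The left side is uniformly convex in $\xi$, with minimum zero at $\xi=0$. So $S$ is a $q$-sphere, and $\xi$ maps it to a generator of $H_q(\R^{q+1}\setminus\{0\})$. On $S$ we have $\tau/2<x_n<2\tau$, and hence $c\tau\le|\xi|^2\le|x|^2\le2\tau/c$. By \eqref{near}, $u\le\frac12(v^++v^-)+2\tau$ there. Using \eqref{avg} and \eqref{K}, we obtain for small $\tau$
\[
w\le-\frac{K\eta c}8\tau+4Kb\tau^2+\frac ac\tau+2\tau\le-3\tau\qquad\text{on }S.
\]

Move $S$ slightly in the $x_n$ direction. By continuity, it becomes a cycle in $\Om_{2\tau}\cap\{w<-2\tau\}$. By \eqref{axis}, $\xi$ does not vanish on this set, so the cycle is nonzero in homology. By Lemma \ref{lem:morse}, $u$ is not tame in $\Om_{2\tau}$.
\end{proof}

\section{Nonexistence for the minimal surface system by a singular barrier}

\begin{prop}\label{prop:mss}
Let $n\ge3$, $m\ge2$, $0<\beta<1$, and $\vp_0\in C^\infty(\pd\Om;\R^m)$. For all small $\rho>0$ there is a Lipschitz map $\vp_\rho:\pd\Om\to\R^m$ such that:

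(i) $\vp_\rho\to\vp_0$ in $C^\alpha$ as $\rho\to0$, for every $\alpha<\beta$;

(ii) no continuous $\psi$ with $|\psi-\vp_\rho|\le\rho^2$ is the datum of a solution of \eqref{mss}.
\end{prop}

\begin{proof}
Take an exposed point as the origin, and translate the target so that $\vp_0(0)=0$. By \eqref{cap}, there is a linear function $\ell(x)$ with $\vp_0^1\le\ell$ on $\pd\Om$. Below, $C$ is independent of $\rho$. The symbol $o(1)$ refers to $\rho\to0$ and is uniform in $\psi$ and in the solution.

\medskip\noindent
\textbf{Step 1: coordinates and model.} We use the scales
\[
\tau=\rho^2,\qquad L=\rho^\beta,\qquad \Lambda=\log(1/L),\qquad H=3L\Lambda^2,
\]
so that $\tau\ll\rho\ll L\ll H\ll1$. Write $x=(x_1,\rho s,x_n)$ with $s\in\R^{n-2}$, and $y=(y_1,y_2,y'')\in\R^m$. Define
\[
X=\frac{x_1}\rho+i\,\frac{x_n-\tau}\tau,\qquad Y=\frac{y_1-H+iy_2}L,\qquad N=|x|^2+|y''|^2,
\]
and let $\cB=\{N\le L^2,\ |Y|\le2\}\subset\R^{n+m}$. Put $c_0=\sqrt c/2$ and $C_1=2/\sqrt c$. By \eqref{cap},
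\begin{equation}\label{inside}
\{|X|\le c_0,\ |s|\le c_0\}\subset\Om,\qquad |s|\le C_1\ \text{ on }\ov\Om\cap\{x_n\le4\tau\}.
\end{equation}

The complex polynomial
\[
\gamma(s)=s_1+i\big(|s|^2-(n-2)s_1^2\big)
\]
is harmonic on $\R^{n-2}$ and vanishes only at $s=0$. The modification $\tilde\gamma=\gamma+i(c_0-|s|)_+$ has no zeros and tends to infinity with $|s|$. So $\kappa=\frac12\inf|\tilde\gamma|$ is positive. Define real linear maps of $\C$ by
\[
T_sY=\gamma(s)Y+\kappa\ov Y,\qquad \tilde T_sY=\tilde\gamma(s)Y+\kappa\ov Y.
\]
Then $\det\tilde T_s>0$ for all $s$, and $T_s=\tilde T_s$ for $|s|\ge c_0$. Consequently,
\begin{equation}\label{T}
\det T_0<0,\qquad \det T_s>0\ \text{ for }|s|\ge c_0,
\end{equation}
and $|T_sY|\ge\kappa|Y|$ in both cases. Let $C_2\ge\kappa$ bound the norms of $T_s$ and $\tilde T_s$ for $|s|\le C_1$. Fix $\sigma,r\in(0,1)$, independent of $\rho$, with
\begin{equation}\label{sigma}
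4C_2\sigma\le c_0,\qquad C_2r+9nC_2^2\sigma^2\le\kappa/8.
\end{equation}
We will force the level sets of a solution to lie near the sets $X=\sigma T_sY$.

\medskip\noindent
\textbf{Step 2: boundary data.} Let $G=\sigma^{-1}\tilde T_s^{-1}X$. By \eqref{inside} and \eqref{sigma}, at points of $\pd\Om\cap\{x_n\le4\tau\}$,
\begin{equation}\label{G}
|G|\le3\quad\Longrightarrow\quad |X|\le3C_2\sigma<c_0,\quad |s|\ge c_0,\quad X=\sigma T_sG.
\end{equation}
The set $\{\im X\ge1\}\times\R^{n-2}$, which corresponds to $x_n\ge2\tau$, is contractible. On it we can write $G=|G|e^{i\vartheta}$, with $\vartheta$ a fixed locally Lipschitz function of $(X,s)$. On $\pd\Om$, put $t=x_n/\tau$ and
\[
\omega=\begin{cases}G/\max(1,|G|/3),&t\le2,\\ 3\exp\big(i[(3-t)\vartheta+(t-2)\pi]\big),&2\le t\le3.\end{cases}
\]
The two formulas agree at $t=2$ by \eqref{G}. Now define
\[
\vp_\rho=\begin{cases}(H+L\re\omega,\ L\im\omega,\ 0),&t\le3,\\
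(4-t)(H-3L,0,0)+(t-3)\vp_0,&3\le t\le4,\\
\vp_0,&t\ge4.\end{cases}
\]
Along $\pd\Om\cap\{t\le4\}$, the functions $X$, $s$ and $t$ are bounded and have Lipschitz constants at most $C/\rho$. Hence $\vp_\rho-\vp_0$ is bounded by $CH$ and has Lipschitz constant at most $CH/\rho$. Its $C^\alpha$ norm is at most $CH\rho^{-\alpha}$, which proves (i).

Suppose now that $f$ is a solution with datum $\psi$, where $|\psi-\vp_\rho|\le\rho^2$. Its boundary graph $\Gamma$ satisfies
\begin{align}
&N\le C\rho^2,\quad |y_2|\le3L+\rho^2,\quad y_1\le H+4L &&\text{if }t\le4,\label{needle}\\
&y_1\le\ell(x)+\rho^2 &&\text{if }t\ge4.\label{base}
\end{align}
We claim that on $\Gamma\cap\cB$,
\begin{equation}\label{model}
t\le2,\qquad |y''|\le\rho^2,\qquad |X|\le3C_2\sigma,\qquad |X-\sigma T_sY|=o(1).
\end{equation}
Indeed, $t\ge4$ would give $y_1\le CL\ll H$, and $2\le t\le4$ would give $|Y|\ge3-o(1)$. So $t\le2$ and $Y=\omega+o(1)$. Then $|\omega|<3$, so $\omega=G$ and \eqref{G} applies.

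\medskip\noindent
\textbf{Step 3: the solution clings to the needle.} We show that
\begin{equation}\label{cling}
N=o(L^2)\qquad\text{on }M\cap\cB.
\end{equation}
Let $d$ be the distance to a line parallel to the $y_1$ axis. The Hessian of $\log d$ has the simple eigenvalues $-d^{-2}$ and $0$, and all the others equal $d^{-2}$. The $n$ smallest add up to $(n-3)d^{-2}\ge0$, so $\log d$ is $n$-convex. By \eqref{green}, the function
\[
W=\mathcal G\big((y_2+i\sqrt N)/L\big)
\]
is, up to an additive constant, an average of such logarithms. It is therefore $n$-convex where $N>0$, and in particular near each point of $M\setminus\Gamma$.

Lemma \ref{lem:mp}, applied to linear functions, shows that $M$ lies in a fixed ball. Hence $0\le W\le2\Lambda$ on $M$. Consider
\[
\Phi_1=y_1-\ell(x)+L\Lambda\,W.
\]
On the part \eqref{base} of $\Gamma$, we have $\Phi_1\le\rho^2+2L\Lambda^2\le H$. On the part \eqref{needle}, we have $W=o(1)$ because $\rho/L\to0$, so $\Phi_1\le H+o(L\Lambda)$. By Lemma \ref{lem:mp}, this last bound holds on all of $M$.

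In $\cB$ we have $y_1-\ell(x)\ge H-CL$. Thus $W=o(1)$ on $M\cap\cB$. Since $\mathcal G$ is continuous and vanishes only on the slit, \eqref{cling} follows.

\medskip\noindent
\textbf{Step 4: locating the level sets.} We show that for small $\rho$,
\begin{equation}\label{level}
|X-\sigma T_sY|\le\kappa\sigma/2\qquad\text{on }M\cap\cB\cap\{|Y|\le1\}.
\end{equation}
Fix $Y_0,e\in\C$ with $|Y_0|\le1$ and $|e|=1$. Define a quadratic polynomial in $(x,y'')$ by
\[
P=\re\big[\ov e\,(X-\sigma T_sY_0)\big]+\frac{n\sigma}{\rho^2}\big(x_1^2+(x_n-\tau)^2+|y''|^2\big).
\]
Since $\gamma$ is harmonic, the Hessian of $P$ in the $n-2$ variables $\rho s$ is trace free. Its eigenvalues there are at most $2n\sigma/\rho^2$, and the remaining $m$ eigenvalues equal $2n\sigma/\rho^2$. So the ordered eigenvalues $\mu_i$ of $D^2P$ on $\R^n\times\R^{m-2}$ satisfy
\begin{equation}\label{mu}
\mu_1+\dots+\mu_{n-2}=0,\qquad \mu_i\ge0\ \text{ for }i>n-2.
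\end{equation}

Fix an integer $k$ with $(2-2\beta)k>2$. Let $p_j$ be the supremum of $P_+$ over $M\cap\cB\cap\{|Y-Y_0|\le jr/k\}$, for $0\le j\le k$. Let $p_\Gamma$ be its supremum over $\Gamma\cap\cB\cap\{|Y-Y_0|\le r\}$. An empty supremum is zero. By \eqref{model} and \eqref{sigma},
\begin{equation}\label{pG}
p_\Gamma\le\sigma\big(C_2r+9nC_2^2\sigma^2\big)+o(1)\le\kappa\sigma/8+o(1),
\end{equation}
and trivially $p_k\le C\rho^{-2}$.

Let $j<k$ and $|Y_1-Y_0|\le jr/k$. On $E=M\cap\cB\cap\{|Y-Y_1|\le r/k\}$, consider
\[
\Phi_2=P+B\big(2N-L^2|Y-Y_1|^2\big),\qquad B=2p_{j+1}\Big(\frac k{rL}\Big)^2.
\]
Its Hessian has the eigenvalues $\mu_i+4B$, together with $-2B$ twice. By \eqref{mu}, the $n$ smallest add up to $4B(n-3)\ge0$. So $\Phi_2$ is $n$-convex.

By \eqref{cling}, $E$ does not meet $\{N=L^2\}$. Its relative boundary in $M$ therefore lies in $\{|Y-Y_1|=r/k\}$, where
\[
\Phi_2\le p_{j+1}+2p_{j+1}\big(o(1)-1\big)\le0.
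\]
On $E\cap\Gamma$ we have $N\le C\rho^2$, so $\Phi_2\le p_\Gamma+C\rho^{2-2\beta}p_{j+1}$. Also $P\le\Phi_2$ where $Y=Y_1$. Applying Lemma \ref{lem:mp} and varying $Y_1$, we obtain
\[
p_j\le p_\Gamma+C\rho^{2-2\beta}p_{j+1}.
\]
Iterating and using \eqref{pG},
\[
p_0\le2p_\Gamma+C\rho^{(2-2\beta)k-2}\le\kappa\sigma/4+o(1).
\]
The second term of $P$ is nonnegative, and all the bounds are uniform in $e$ and $Y_0$. This proves \eqref{level}.

\medskip\noindent
\textbf{Step 5: degree.} Let $D=\{X\in\C:|X|\le c_0\}$. Given $X\in D$, start at the point with coordinates $(X,s=0)$ and move in the $s_1$ direction. By \eqref{cap} and \eqref{inside}, we leave $\Om$ at a unique point $s=s(X)$. It depends continuously on $X$, and $c_0\le|s(X)|\le C_1$. For $\theta\in[0,1]$, let $Z_\theta(X)\in M$ be the point of the graph lying over $(X,\theta s(X))$, and let $Y_\theta(X)$ be its $Y$ coordinate. Put
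\[
V=\{(\theta,X)\in[0,1]\times D:\ Z_\theta(X)\in\cB,\ |Y_\theta(X)|<1\}.
\]
By \eqref{level}, $|X|\le\frac32C_2\sigma<c_0$ on $\ov V$. Together with \eqref{cling}, this shows that $V$ is open in $[0,1]\times\C$, and that $|Y_\theta|=1$ on its relative boundary. By homotopy invariance, the Brouwer degree $d=\deg(Y_\theta,V_\theta,0)$ on the slices $V_\theta$ does not depend on $\theta$.

For $\theta\in\{0,1\}$, the inequality following \eqref{T} gives $|\sigma T_{\theta s(X)}Y_\theta|\ge\kappa\sigma$ on $\pd V_\theta$. By \eqref{level}, the straight homotopy from this map to the identity $X$ has no zeros on $\pd V_\theta$. The family $T_{\theta s(X)}$ can be deformed to the constant $T_{\theta s(0)}$ through invertible maps by contracting $D$. Hence
\[
\deg(\mathrm{id},V_\theta,0)=\big(\operatorname{sign}\det T_{\theta s(0)}\big)\,d,\qquad\theta=0,1.
\]
The left side is $1$ if $0\in V_\theta$, and is $0$ otherwise. For $\theta=0$, \eqref{T} gives $d\le0$. For $\theta=1$, the point $Z_1(0)$ lies on $\Gamma$, over a point where $G=0$. So it belongs to $\cB$ and has $Y=o(1)$. Thus $0\in V_1$, and \eqref{T} gives $d=1$. This contradiction proves (ii).
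\end{proof}

\section{Proof of the Theorems}

\textbf{Theorem \ref{thm:mss}.} Let $\cU$ be the interior, in $C(\pd\Om;\R^m)$, of the set of data without a solution. Given a smooth $\vp_0$ and $\beta<1$, Proposition \ref{prop:mss} provides Lipschitz maps $\vp_\rho\in\cU$ which converge to $\vp_0$ in $C^\alpha$ for $\alpha<\beta$. A Lipschitz map is a $C^\alpha$ limit of smooth maps for each $\alpha<1$, and $\cU$ is open. So we may take the approximating maps to be smooth. A diagonal sequence with $\beta\to1$ gives (ii).

\medskip\noindent
\textbf{Theorem \ref{thm:slag}.} For $x_0\in\pd\Om$ and $j\in\mathbb N$, let $\cU_{x_0,j}$ be the interior, in $C(\pd\Om)$, of the set of data whose solution is not tame in $\Om\cap B_{1/j}(x_0)$. Apply Proposition \ref{prop:slag} at $x_0$. For small $\tau$, the cap $\Om_{2\tau}$ lies in $B_{1/j}(x_0)$, so $\vp_\tau\in\cU_{x_0,j}$. By interpolation, $\vp_\tau\to\vp_0$ in $C^{1,\alpha}$ for all $\alpha<1$. Thus any of the sets $\cU_{x_0,j}$ can serve as $\cU$. Their intersection over all $j$, and over a countable dense set of points $x_0$, is the required residual set.

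\medskip\noindent
\textbf{Theorem \ref{thm:dich}.} The nowhere density statements follow from Theorems \ref{thm:mss} and \ref{thm:slag}. The other statements are known. System \eqref{mss} has a classical solution for all continuous data when $m=1$ \cite{JS68,BDM69} and when $n=2$ \cite{O86,LO77}. For $|\Theta|\ge(n-2)\pi/2$, the viscosity solution of \cite{HL09} is analytic in $\Om$ by \cite{WY09,WY14}. \qed

\begin{thebibliography}{BDM69}

\bibitem[AF59]{AF59} A. Andreotti, T. Frankel, The Lefschetz theorem on hyperplane sections, Ann. of Math. 69 (1959).

\bibitem[BOS26]{BOS} A. Bhattacharya, G. Orriols, A. Skorobogatova, Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs, arXiv:2608.27324.

\bibitem[BDM69]{BDM69} E. Bombieri, E. De Giorgi, M. Miranda, Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche, Arch. Rational Mech. Anal. 32 (1969).

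\bibitem[DF85]{DF85} K. Diederich, J. E. Forn\ae ss, Smoothing $q$-convex functions and vanishing theorems, Invent. Math. 82 (1985).

\bibitem[DJX17]{DJX} Q. Ding, J. Jost, Y. L. Xin, Existence and non-existence of minimal graphs, arXiv:1701.01674.

\bibitem[FLW26]{FLW} Z. Fan, C. Li, Z. Wang, Failure of interior H\"older and gradient estimates for the subcritical special Lagrangian equation, arXiv:2609.01531.

\bibitem[HL82]{HL82} R. Harvey, H. B. Lawson, Calibrated geometries, Acta Math. 148 (1982).

\bibitem[HL09]{HL09} F. R. Harvey, H. B. Lawson, Dirichlet duality and the nonlinear Dirichlet problem, Comm. Pure Appl. Math. 62 (2009).

\bibitem[JS68]{JS68} H. Jenkins, J. Serrin, The Dirichlet problem for the minimal surface equation in higher dimensions, J. Reine Angew. Math. 229 (1968).

\bibitem[K87]{K87} N. Korevaar, A priori interior gradient bounds for solutions to elliptic Weingarten equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987).

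\bibitem[La96]{La96} R. S. Laugesen, Injectivity can fail for higher-dimensional harmonic extensions, Complex Variables Theory Appl. 28 (1996).

\bibitem[LO77]{LO77} H. B. Lawson, R. Osserman, Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system, Acta Math. 139 (1977).

\bibitem[M63]{M63} J. Milnor, \emph{Morse Theory}, Princeton University Press, 1963.

\bibitem[MS24]{MS24} C. Mooney, O. Savin, Non-$C^1$ solutions to the special Lagrangian equation, Duke Math. J. 173 (2024).

\bibitem[NV10]{NV10} N. Nadirashvili, S. Vl\u adu\c t, Singular solution to special Lagrangian equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010).

\bibitem[O86]{O86} R. Osserman, \emph{A Survey of Minimal Surfaces}, 2nd ed., Dover, 1986.

\bibitem[Sa07]{Sa07} O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007).

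\bibitem[S24]{S24} R. Shankar, Hessian estimates for special Lagrangian equation by doubling, arXiv preprint, January 2024.

\bibitem[W04]{W04} M.-T. Wang, The Dirichlet problem for the minimal surface system in arbitrary dimensions and codimensions, Comm. Pure Appl. Math. 57 (2004).

\bibitem[WY13]{WY13} D. Wang, Y. Yuan, Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems, Amer. J. Math. 135 (2013).

\bibitem[WY14]{WY14} D. Wang, Y. Yuan, Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions, Amer. J. Math. 136 (2014).

\bibitem[WY09]{WY09} M. Warren, Y. Yuan, Explicit gradient estimates for minimal Lagrangian surfaces of dimension two, Math. Z. 262 (2009).

\bibitem[Wh10]{Wh10} B. White, The maximum principle for minimal varieties of arbitrary codimension, Comm. Anal. Geom. 18 (2010).

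\end{thebibliography}

\end{document}
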